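\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bA}{\mathbf A}
\newcommand{\tOm}{\tilde\Omega}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\pa}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}

\newtheorem{thm}{Theorem}[section]
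\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Landau--Lifshitz equation with stray field]{Global regularity and scattering for the undamped Landau--Lifshitz equation with stray field in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Landau--Lifshitz equation of micromagnetics describes a magnetization which precesses under exchange, anisotropy, an applied field and its own stray field. The nonlocal stray field produces resonant quadratic interactions. It also makes the spin wave dispersion relation degenerate, and discontinuous at zero frequency.

We prove that small, smooth and localized perturbations of the uniformly magnetized state in $\R^3$ exist for all time, decay and scatter, without any damping. The result covers every uniaxial anisotropy and axial applied field for which the spin wave spectrum has a gap. The proof uses the rotation vector field about the axis and a transversality property of resonant triads.
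\end{abstract}

\maketitle

\section{Introduction}
We study the Cauchy problem for the undamped Landau--Lifshitz equation
\begin{equation}\label{LL}
\left\{\begin{aligned}
&\pa_t m=-m\times(\Delta m+\kappa m_3e_3+he_3+H_d),\\
&\operatorname{curl}H_d=0,\qquad \div(H_d+m)=0,\\
&m|_{t=0}=m_0.
\end{aligned}\right.
\end{equation}
The unknown $m:\R\times\R^3\to\mathbb S^2$ is the magnetization, and it tends to $e_3$ at spatial infinity. The constants $\kappa,h\in\R$ measure the anisotropy and the applied field. The stray field $H_d\in L^2$ is
\[
H_d=-\cP(m-e_3),\qquad \cP=\nabla\Delta^{-1}\div .
\]

The equation goes back to Landau and Lifshitz \cite{LL}. The small oscillations about $m=e_3$ are the dipole-exchange spin waves of Holstein--Primakoff \cite{HP} and Herring--Kittel \cite{HK}. Their frequency is
\begin{equation}\label{omega}
\om(\xi)=\sqrt{(|\xi|^2+a)(|\xi|^2+a+\sin^2\theta)},\qquad a=h+\kappa,
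\end{equation}
where $\theta$ is the angle between $\xi$ and $e_3$. The stray field allows one spin wave to split into two, and two to merge into one. Our question is whether dispersion alone can control these processes.

If only $\Delta m$ is kept in the effective field, \eqref{LL} is the Schr\"odinger map equation. Its study was begun by Sulem--Sulem--Bardos \cite{SSB}. Small data in critical spaces were treated by Ionescu--Kenig \cite{IK}, Bejenaru \cite{B} and Bejenaru--Ionescu--Kenig--Tataru \cite{BIKT}. Near a constant map that equation is cubic, and it remains cubic when $\kappa$ and $h$ are added. Small global solutions for Schr\"odinger maps coupled to a fluid or to an elastic body were obtained by Huang--Zhao \cite{HZ} and Hao--Huang--Jiang--Zhao \cite{HHJZ}. Ibrahim--Melcher--Shimizu \cite{IMS} recently proved an undamped asymptotic stability theorem for one-dimensional chiral walls. None of these models contains the stray field.

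With the magnetic field generated by $m$, Visintin \cite{V} constructed global weak solutions and Carbou--Fabrie \cite{CF} local regular ones, for the damped equation. Joly--M\'etivier--Rauch \cite{JMR} obtained global solutions when the exchange term is dropped. Chen--Wang \cite{CW} proved local regularity for the undamped flow in bounded domains, and noted that the stray field does not affect their analysis. We know of no earlier small data global regularity theorem for \eqref{LL}.

The stray field matters for long times because it makes the equation quadratic. In three dimensions, quadratic Schr\"odinger equations have been treated by vector fields \cite{HMN}, by space-time resonances \cite{GMS}, and very recently by trilinear restriction estimates \cite{BBC}. Ionescu--Pausader \cite{IP} handled Klein--Gordon systems with nondegenerate space-time resonances. Guo--Pausader--Widmayer \cite{GPW} handled the degenerate anisotropic dispersion of rotating fluids, using scaling and axial symmetry. These results do not apply to \eqref{omega}.

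\subsection{The main theorem}
Write $u=m-e_3$ and $u_\perp=(u_1,u_2,0)$. Then \eqref{LL} reads
\begin{equation}\label{Lu}
\pa_tu=(e_3+u)\times Lu,\qquad Lu=-\Delta u+\kappa u_\perp+hu+\cP u,
\end{equation}
and it conserves the energy
\begin{equation}\label{energy}
\mathcal E=\frac12\int e(u)\,dx,\qquad e(u)=|\nabla u|^2+\kappa|u_\perp|^2+h|u|^2+|\cP u|^2 .
\end{equation}
We identify horizontal vectors with complex numbers. The linearized equation is then $\pa_t\psi=i\cL\psi$, with the real-linear operator
\[
\cL=-\Delta+a+\nabla_\perp\Delta^{-1}\div_\perp,\qquad \nabla_\perp=(\pa_1,\pa_2).
\]
We denote its flow by $e^{it\cL}$.

\begin{thm}[Global regularity and scattering]\label{main}
Let $h+\kappa>0$. There are $\ep_0,\delta_0>0$ such that the following holds. If $m_0:\R^3\to\mathbb S^2$ satisfies
\begin{equation}\label{data}
\|m_0-e_3\|_{H^{20}}+\|\jb x(m_0-e_3)\|_{H^{11}}\le\ep\le\ep_0,
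\end{equation}
then \eqref{LL} has a unique global solution with $m-e_3\in L^\infty(\R;H^{20})\cap C(\R;H^{19})$. It obeys
\begin{equation}\label{thm-bounds}
\|m(t)-e_3\|_{H^{20}}\les\ep,\qquad \|m(t)-e_3\|_{L^\infty}+\|H_d(t)\|_{L^\infty}\les\ep\jb t^{-\delta_0}.
\end{equation}
Moreover, there are $\psi_\pm\in H^{20}$ such that, for $\pm t\ge0$,
\begin{equation}\label{thm-scatter}
\|(m_1+im_2)(t)-e^{it\cL}\psi_\pm\|_{H^{19}}+\|m_3(t)-1\|_{H^{19}}\les\ep\jb t^{-\delta_0}.
\end{equation}
\end{thm}

\begin{rem}
The data need not have any symmetry. The condition $h+\kappa>0$ is the whole range of linear stability, up to its endpoint: if $a<0$, then $\om^2<0$ on an open set of frequencies. We do not treat the endpoint $a=0$. The regularity and the rate $\delta_0$ are not optimal.
\end{rem}

\subsection{Main ideas}
There are three obstacles. Every ray contains a solution of $\om(2\xi)=2\om(\xi)$, which is a space-time resonance in the sense of \cite{GMS}. The Hessian of $\om$ degenerates. Finally, $\om$ is discontinuous at $0$, and for $a<1/3$ there are resonant triads in which all three frequencies are arbitrarily small.

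\emph{1. A single vector field.} The Galilean operator does not commute with the equation. Replacing it by generators of symmetries of the nonlinear problem is a technique of \cite{HMN}, used for coupled Schr\"odinger maps in \cite{HZ,HHJZ}. Those works have scaling and all rotations. Besides translations, we have only the rotation about $e_3$. We use it to reduce trilinear integrals to a meridian plane. See \cite{GLNW,DIP} for earlier uses of angular regularity in quadratic problems.

\emph{2. Transversality.} We show, for every $a>0$, that the three group velocities of a resonant triad never all coincide. A quantitative version holds uniformly at zero and infinite frequency, because the quadratic symbol vanishes on the axis and on the equator. A Cauchy--Schwarz argument of the kind developed in \cite{T} then gives a trilinear estimate which loses only powers of $\log T$ on a time interval of length $T$. We state it in the space $V^2$, see \cite{HHK}.

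\emph{3. A power gain.} The local conservation of energy shows that the solution at time $S$ lives essentially in $|x|\le S^{1+}$. We compare the profile at time $T$ with its localized values at two earlier times, $T^\alpha$ and $T^{1-\beta}$. This gains a small power of $T$, which absorbs the logarithms. Semialgebraic geometry supplies the required information on $\om$, so no classification of caustics is needed.

\subsection{Notations}
Implicit constants may depend on $h$ and $\kappa$. We set $\jb{f,g}=\Re\int f\bar g\,dx$ and $\ell=\log(2+T)$. We fix a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The sharp Fourier projection to $|\xi|\le\la$ is $P_{\le\la}$. A \emph{multiplier of order $k$} is an operator $f\mapsto M_1(D)f+\overline{M_2(D)f}$ with $|\pa^\nu M_j(\xi)|\les_\nu\jb\xi^k|\xi|^{-|\nu|}$. A \emph{ring of width $\la$} is a set $\{\xi:(|\xi_\perp|,\xi_3)\in\square\}$, where $\square\subset[0,\infty)\times\R$ is a square of side $\la$ parallel to the axes.

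\subsection{Outline}
Section \ref{sec2} puts \eqref{LL} in diagonal form. Section \ref{sec3} contains the linear estimates, the spaces and the bootstrap proposition. Section \ref{sec4} proves transversality and the trilinear estimates. Section \ref{sec5} obtains the power gain, and Section \ref{sec6} closes the argument.

\section{The diagonalized equations}\label{sec2}
We use the stereographic coordinate $\psi=2(m_1+im_2)/(1+m_3)$. The metric of the sphere is $g|d\psi|^2$ with $g=(1+|\psi|^2/4)^{-2}$, and $m\times$ becomes multiplication by $i$. Hence \eqref{Lu} is $\pa_t\psi=ig^{-1}\nabla_\psi\mathcal E$.

Let $\cK\psi=\pa_3\Delta^{-1}\div_\perp\psi$. Define a symmetric real-trilinear form $b$ and a bilinear map $Q$ by
\[
b(w_1,w_2,w_3)=\jb{Q(w_1,w_2),w_3}=-\frac12\sum_{\rm cyclic}\int\Re(w_1\bar w_2)\,\cK w_3\,dx .
\]
Since $u_\perp=\psi+O(|\psi|^3)$ and $u_3=-|\psi|^2/2+O(|\psi|^4)$, the quadratic and cubic parts of $\mathcal E$ are $\frac12\jb{\cL\psi,\psi}$ and $\frac13b(\psi,\psi,\psi)$. Therefore
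\begin{equation}\label{eq}
-i\pa_t\psi=\cL\psi+Q(\psi,\psi)+\cN,\qquad
\cN=\frac{2\bar\psi\,\nabla\psi\cdot\nabla\psi}{4+|\psi|^2}+\sum F(\psi)\,\cR\,G(\psi).
\end{equation}
The last sum is finite, and each $\cR$ is the identity or an entry of $\cP$. The functions $F,G$ are smooth, $G(0)=0$, and their orders of vanishing at $0$ add up to at least three. Each $F$ can be taken to be constant or to vanish at $0$. The symbol of $\cK$ is bounded by
\[
\fm(\xi)=|\xi_\perp||\xi_3|/|\xi|^2 .
\]

Set $r=|\xi|$ and $A=r^2+a$. Define the bounded function $y\ge0$ by
\begin{equation}\label{y}
A(e^{2y}-1)=\sin^2\theta,\qquad\text{so that}\quad \om=Ae^y .
\end{equation}
The operator $\cS\psi=(D_1+iD_2)^2|D_\perp|^{-2}\bar\psi$ is a symmetric involution. It anticommutes with $i$ and commutes with real even multipliers. We have
\[
\cL=A+\tfrac12\sin^2\theta\,(1+\cS)=\om e^{y\cS}.
\]
Thus the transformation $\cB=e^{y\cS/2}$ of \cite{HP} satisfies $\cB i=i\cB^{-1}$ and $\cB\, i\cL=i\om\cB$. Both $\cB$ and $\cB^{-1}$ are multipliers of order $0$. Define the profile $f$ by
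\[
\psi=\cU f,\qquad (\cU f)(t)=\cB^{-1}e^{it\om(D)}f(t).
\]
Then \eqref{eq} is equivalent to
\begin{equation}\label{profile}
\jb{\pa_tf,\phi}=\jb{Q(\psi,\psi)+\cN,\ \cU(-i\phi)}\qquad\text{for all }\phi\in L^2 .
\end{equation}

We also view $\om$ as a function of $\eta=(\rho,z)=r(\sin\theta,\cos\theta)\in\R^2\setminus\{0\}$, even in $\rho$. Its gradient $\nabla\om(\eta)=(p,q)$ is
\begin{equation}\label{pq}
p=2\rho\cosh y+e^{-y}\frac{\rho z^2}{r^4},\qquad q=2z\cosh y-e^{-y}\frac{\rho^2z}{r^4}.
\end{equation}
In particular,
\begin{equation}\label{pq2}
p\rho+qz=2r^2\cosh y,\qquad pz-q\rho=e^{-y}\frac{\rho z}{r^2},\qquad |p|\ge2|\rho|,\qquad |\rho p|\gtrsim\fm^2 .
\end{equation}
The two square roots in $\om=A^{1/2}(A+\sin^2\theta)^{1/2}$ are convex in $r$. The product rule gives
\begin{equation}\label{convex}
\pa_r^2\om\ge a/A+2r^2/\om\gtrsim1 .
\end{equation}

Let $R_\vartheta$ be the rotation about $e_3$. Equation \eqref{eq} is invariant under $\psi\mapsto e^{-i\vartheta}\psi\circ R_\vartheta$, whose generator is
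\[
\tOm=\Omega-i,\qquad \Omega=x_1\pa_2-x_2\pa_1 .
\]
So $\tOm\psi$ solves the linearization of \eqref{eq} at $\psi$. Also, $\tOm$ commutes with $\cU$.

Finally we record an energy identity. Put $\bA=4\bar\psi\nabla\psi/(4+|\psi|^2)$, and note that $\Re\bA=-\nabla\log g$. If $-i\pa_tw=-\Delta w+\bA\cdot\nabla w+F$, then
\begin{equation}\label{weighted}
\frac d{dt}\int g|w|^2=2\jb{iF,gw}+\int\big(\pa_tg+\div(g\Im\bA)\big)|w|^2 .
\end{equation}

\begin{prop}[Local solutions]\label{local}
Let $\psi_0,\tOm\psi_0\in H^\infty$. Then \eqref{eq} has a local solution with $\psi,\tOm\psi\in C^1_tH^\infty$, which continues as long as $\|\psi\|_{H^{20}}$ is bounded. Any two solutions bounded in $H^{20}$ satisfy $\|(\psi-\psi')(t)\|_{L^2}\le Ce^{Ct}\|\psi_0-\psi_0'\|_{L^2}$.
\end{prop}
\begin{proof}
Add $\varepsilon\Delta\psi$ to $\pa_t\psi$, and solve this semilinear parabolic problem by contraction. The new term contributes at most $\varepsilon\int\Delta g\,|w|^2$ to \eqref{weighted}. Take $w=\pa^\nu\psi$ and use the Moser inequalities. For $k\ge20$ we get, uniformly in $\varepsilon\le1$,
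\[
\frac d{dt}\sum_{|\nu|\le k}\int g|\pa^\nu\psi|^2\le C_k(\|\psi\|_{H^{20}})\|\psi\|_{H^k}^2 .
\]
Letting $\varepsilon\to0$ gives existence and the continuation criterion.

For $w=\psi-\psi'$, identity \eqref{weighted} applies with $\|F\|_{L^2}\les\|w\|_{L^2}+\|\nabla w\|_{L^4}^2$. Since $\|\nabla w\|_{L^4}^2\les\|w\|_{L^2}\|\nabla^2w\|_{L^\infty}$, the difference estimate follows. For $H^\infty$ solutions the differentiated equation gives the same estimate in each $H^k$, $k\ge3$. Applying it to $\psi'=e^{-i\vartheta}\psi\circ R_\vartheta$ and letting $\vartheta\to0$ shows that $\tOm\psi\in H^\infty$.
\end{proof}

\section{Function spaces and the main proposition}\label{sec3}

\subsection{Some linear estimates}
The function $\om$ and its derivatives are semialgebraic. We use three standard facts, see \cite{BCR}.
\begin{enumerate}
\item[(S1)] A set defined from semialgebraic sets by a first-order formula is semialgebraic.
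\item[(S2)] In a semialgebraic family of sets, the number of connected components is bounded.
\item[(S3)] A positive semialgebraic function of $K\ge1$ exceeds $K^{-C}$, for some $C$ and all large $K$.
\end{enumerate}
By (S2), the functions $\Phi(s)$ in a semialgebraic family have a bounded number of intervals of monotonicity. Hence, uniformly in the family and for all $k\ge0$,
\begin{equation}\label{indicatrix}
\int k(\Phi(s))\,|\Phi'(s)|\,ds\les\|k\|_{L^1(\R)} .
\end{equation}

\begin{lemma}[Strichartz estimates]\label{strichartz}
Let $\hat\varphi$ be supported in a ring $E$ of width $\la$, and let $I$ be a bounded interval. Then
\[
\|e^{it\om}\varphi\|_{L^4(\R^4)}\les\la^{1/4}\|\varphi\|_{L^2},\qquad
\|e^{it\om}\varphi\|_{L^2(I;L^\infty)}^2\les\la\log\Big(2+\frac{|I||E|}\la\Big)\|\varphi\|_{L^2}^2 .
\]
\end{lemma}
\begin{proof}
By the $TT^*$ argument, it is enough to bound $\int_Ee^{i(t\om+x\cdot\xi)}d\xi$ by $C\la/|t|$, since it is also bounded by $|E|$. Write $J_0(s)=\sum_\pm e^{\pm is}j_\pm(s)$, with $|j_\pm|+\jb s|j_\pm'|\les\jb s^{-1/2}$. With $X=|x_\perp|$, we have to estimate
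\[
\int_\square e^{i\Psi}j_\pm(\rho X)\,\rho\,d\rho\,dz,\qquad \Psi=t\om\pm\rho X+zx_3 .
\]

Where $\rho\ge X/|t|$, we have $|\rho/\pa_\rho\Psi|\le1/|t|$ by \eqref{pq2}. This quotient has a bounded number of intervals of monotonicity, and $j_\pm$ has bounded variation. So the $\rho$ integral is $O(1/|t|)$ after one integration by parts. The $z$ integral gives the factor $\la$.

Where $\rho<X/|t|$, use polar coordinates and let $\bar r=\max_\square r$. On each ray the amplitude $r\rho j_\pm(\rho X)$ has supremum and variation $O(\bar r|t|^{-1/2})$. By \eqref{convex} and van der Corput's lemma, the $r$ integral is $O(\bar r/|t|)$. The square subtends an angle $O(\la/\bar r)$, which gives the claim.
\end{proof}

\begin{lemma}[Nonstationary phase]\label{nonstat}
Fix $c>0$. Let $t\in[T,2T]$, $1\le K\le T^{1/100}$ and $T^{-2/5}\le\mu\le1$. Suppose that $\hat\varphi$ is supported in $K^{-1}\le|\xi|\le2K$ and that $|\pa^\nu\hat\varphi|\les_\nu T(\mu T^{1-c})^{|\nu|}$. If $|x/t+\nabla\om|\ge\mu$ on the support of $\hat\varphi$, then $|e^{it\om}\varphi(x)|\les T^{-100}$.
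\end{lemma}
\begin{proof}
On the support, $|\pa^\nu\om|\les_\nu K^{|\nu|}$ for $\nu\ne0$. Each integration by parts therefore gains the factor $T^{-c}+K^2/(\mu^2T)$.
\end{proof}

\begin{lemma}[The group velocity]\label{fibres}
The fibres of $\nabla\om$ are finite and of bounded cardinality, both in the plane and in $\R^3$. Moreover, there is $C_0\ge1$ such that, for all large $K$ and all $v\in\R^2$, the set
\[
E(K,\mu,v)=\{\eta:K^{-1}\le|\eta|\le2K,\ |\nabla\om(\eta)-v|\le\mu\}
\]
with $\mu=K^{-C_0}$ is covered by $O(1)$ squares of side $K^{-3}$.
\end{lemma}
\begin{proof}
Since $\nabla_\perp\om$ is a positive multiple of $\xi_\perp$, it suffices to consider planar fibres over $(p,q)$ with $p\ge0$. If $p=0$, then $\rho=0$ and $z=q/2$.

Let $p>0$, so that $\rho>0$. By \eqref{convex}, at most one point of the fibre has $z=0$. At the other points, the first two identities in \eqref{pq2} give
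\[
1+e^{-2y}=p^2-q^2+2pq\cot2\theta,\qquad r=\frac{p\sin\theta+q\cos\theta}{2\cosh y}.
\]
If $q\ne0$, then $(r,\theta)$ is one of two real-analytic functions of $y\in\R$. For each of them, \eqref{y} is an analytic equation in $y$ which fails for all large $y$. It thus has finitely many solutions $y\ge0$. If $q=0$, then $y>0$ is determined, and \eqref{y} is an affine equation for $\sin^2\theta$ with nonzero constant term. So all fibres are finite, and (S2) bounds their cardinality.

Let $\mu_*(K)$ be the supremum of those $\mu\le1$ such that, for every $v$, neither coordinate projection of $E(K,\mu,v)$ contains an interval of length $K^{-3}$. Then $\mu_*(K)>0$. Otherwise compactness would give a fibre whose projection contains an interval. By (S1) and (S3), $\mu_*(K)>K^{-C_0}$ for large $K$. By (S2) each projection is a union of $O(1)$ intervals, which proves the covering.
\end{proof}

\subsection{Vector fields and function spaces}
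Set $\|\varphi\|_{Y^s}=\|\jb\Omega^{3/5}\varphi\|_{H^s}$. Expanding in angular Fourier series and using H\"older's inequality, we get
\begin{equation}\label{interp}
\|\varphi\|_{Y^{23/2}}\les\|\varphi\|_{L^2}^{1/10}\big(\|\varphi\|_{H^{39/2}}+\|\tOm\varphi\|_{H^{19/2}}\big)^{9/10}.
\end{equation}
Here we used $\frac3{10}\cdot\frac{39}2+\frac35\cdot\frac{19}2>\frac{23}2$. Also $\|\pa^\nu\varphi\|_{Y^s}\les\|\varphi\|_{Y^{s+|\nu|}}$, since $\pa^\nu$ shifts angular modes by at most $|\nu|$.

Let $T\ge1$, let $I$ be an interval of length at most $2T$, and let $H$ be a Hilbert space. Define
\[
\|f\|_{\dot VH}^2=\sup_{t_0<\dots<t_n\in I}\sum_j\|f(t_{j+1})-f(t_j)\|_H^2,\qquad
\|f\|_{VH}=\sup_I\|f\|_H+\|f\|_{\dot VH}.
\]
We extend $f$ by zero outside $I$, and denote the Fourier transform in time by $\tilde f(\tau)$. With the constant $c_0\in(0,a/2)$ of Lemma \ref{transversal} below, put
\[
f^\flat=\chi(6|D_t|/c_0)f,\qquad f^\sharp=f-f^\flat,\qquad
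\|f\|_{WH}=\big\|(T^{-1}+|\tau|)^{1/2}\tilde f\big\|_{L^2_\tau H}.
\]
The definition gives $\int\|f(t+s)-f(t)\|_H^2dt\les|s|\|f\|_{VH}^2$. Hence $\int_{|\tau|\sim\la}\|\tilde f\|_H^2\les\la^{-1}\|f\|_{VH}^2$, and so
\begin{equation}\label{mod}
\begin{gathered}
\|f^\sharp\|_{L^2_tH\cap L^\infty_tH}+\|f^\flat\|_{L_t^\infty H}+\ell^{-1}\|f^\flat\|_{WH}\les\|f\|_{VH},\\
\int\|\widetilde{f^\flat}(\tau)\|_H\,d\tau\les\ell\,\|f^\flat\|_{WH}.
\end{gathered}
\end{equation}
The second line transfers Lemma \ref{strichartz} to $e^{it\om}f^\flat$. For $f^\sharp$ we can use Bernstein's inequality. Thus, for multipliers $M$ of order $0$,
\begin{equation}\label{L2Linf}
\|Me^{it\om}P_{\le\la}f\|_{L^2(I;L^\infty)}\les\ell^3\la^{1/2}\jb\la\|f\|_{VL^2},\qquad
\|Me^{it\om}f\|_{L^2(I;L^\infty)}\les\ell^3\|f\|_{VH^2}.
\end{equation}
The quadratic terms will be estimated through the symmetric form
\[
\cT_I(f_1,f_2,f_3)=\int_Ib(\cU f_1,\cU f_2,\cU f_3)\,dt .
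\]

\subsection{The bootstrap proposition}
Assumption \eqref{data} implies
\begin{equation}\label{data2}
\|\psi_0\|_{H^{20}}+\|\tOm\psi_0\|_{H^{10}}+\|\jb x\psi_0\|_{L^2}\les\ep .
\end{equation}
Given $T_*>0$, put $I_1=[0,2]\cap[0,T_*]$, and $I_T=[T,2T]\cap[0,T_*]$ for $T=2,4,8,\dots$. We write $V_T$ and $\dot V_T$ for the norms on $I_T$, and ignore empty intervals.

\begin{prop}[Bootstrap proposition]\label{boot}
There is $\delta>0$, depending only on $a$, with the following property. Let $\psi$ be a solution on $[0,T_*]$ as in Proposition \ref{local}, with data satisfying \eqref{data2}. Let $\ep\le\ep_1\ll1$, and assume that for all $t\le T_*$ and all dyadic $T$,
\begin{gather}
\|\psi(t)\|_{H^{20}}+\|\tOm\psi(t)\|_{H^{10}}\le\ep_1,\label{B1}\\
\|f\|_{V_TH^{39/2}}+\|\tOm f\|_{V_TH^{19/2}}\le\ep_1,\label{B2}\\
T^\delta\|f\|_{\dot V_TL^2}\le\ep_1.\label{B3}
\end{gather}
Then the three left-hand sides are $O(\ep+\ep_1^{3/2})$, uniformly in $T_*$.
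\end{prop}

\section{Resonances and trilinear estimates}\label{sec4}
We begin with the algebraic fact on which the proof rests.

\begin{lemma}\label{algebra}
Let $\eta_1,\eta_2$ and $\eta_3=\eta_1+\eta_2$ be nonzero vectors in $\R^2$. If $\nabla\om$ takes the same value at all three, then $\om(\eta_3)<\om(\eta_1)+\om(\eta_2)$.
\end{lemma}
\begin{proof}
Write $[F]=F(\eta_1)+F(\eta_2)-F(\eta_3)$, which vanishes for linear $F$. Let $(p,q)$ be the common gradient. If $p=0$, then all $\eta_j$ equal $(0,q/2)$, which is impossible. By reflection we may assume $p>0$, so that all $\rho_j>0$. By \eqref{pq2}, $[r^2\cosh y]=0$. Since $\om=(r^2+a)e^y$, it follows that
\begin{equation}\label{bracket}
[\om]=a[\cosh y]+X=a[e^y]+X',\qquad X=[A\sinh y],\quad X'=[r^2\sinh y].
\end{equation}

We claim that $\operatorname{sgn}X=-\operatorname{sgn}X'$. Put $\sigma=2\cosh y-e^{-y}\rho^2/r^4$ and $n=e^{-y}\rho/r^2>0$. At the three points, \eqref{pq} says that $q=\sigma z$ and $p=\sigma\rho+n$. Hence
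\[
2A\sinh y=n\rho=p\rho-\sigma\rho^2,\qquad r^2e^y=\frac\rho n=\frac\rho p+\frac{\sigma\rho^2}{pn}.
\]
This gives $X=-\frac12[\sigma\rho^2]$ and $X'=p^{-1}[\sigma\rho^2/n]$.

Suppose $q\ne0$. Then $z_j\neq0$, and $w_j:=n_jz_j=pz_j-q\rho_j$ satisfies $w_3=w_1+w_2$. With $d=\rho_1z_2-\rho_2z_1$ we find
\[
[\sigma\rho^2]=q\Big[\frac{\rho^2}z\Big]=\frac{qd^2}{z_1z_2z_3},\qquad
\Big[\frac{\sigma\rho^2}n\Big]=q\Big[\frac{\rho^2}w\Big]=\frac{qp^2d^2}{w_1w_2w_3}.
\]
These have the same sign. Suppose $q=0$. Then $\sigma_j=0$ unless $z_j=0$. At most one $z_j$ vanishes, since otherwise the three points lie on one ray, contrary to \eqref{convex}. So both brackets have at most one nonzero term, with the same index. The claim follows.

If $y_3\le\max(y_1,y_2)$, then $[\cosh y]$ and $[e^y]$ are positive. One of $X,X'$ is nonnegative, so $[\om]>0$ by \eqref{bracket}. If $y_3>\max(y_1,y_2)$, then
\[
X'=\sum_{j=1,2}r_j^2\cosh y_j\,(\tanh y_j-\tanh y_3)<0 .
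\]
Thus $X>0$ and $a[\sinh y]=X-X'>0$. The function $\sqrt{1+s^2}$ is increasing and subadditive on $[0,\infty)$, so $[\cosh y]>0$. Again $[\om]>0$.
\end{proof}

A \emph{triad} is a triple $\eta_j=(\rho_j,z_j)\in\R^2\setminus\{0\}$ such that
\[
\eta_1+\eta_2-\eta_3=(\zeta,0),\qquad|\zeta|\le\min_j|\rho_j| .
\]
A subscript $j$ denotes evaluation at $\eta_j$, and $v_j=(p_j,q_j)$. For $\{i,j,k\}=\{1,2,3\}$ put
\[
\Phi=\om_1+\om_2-\om_3,\qquad r_*=\min(r_1,r_2,r_3),\qquad
B_k=|v_i-v_j|+\frac{|\zeta|}{r_*}\big(|p_i|+|p_j|\big).
\]

\begin{lemma}[Uniform transversality]\label{transversal}
There is $c_0\in(0,a/2)$ such that every triad with $|\Phi|\le c_0$ satisfies
\[
\max_j\fm_j^2\les\max_k|p_k|B_k .
\]
\end{lemma}
\begin{proof}
Let $B$, $\bar\rho$, $\bar p$ and $R$ be the maxima of $B_j$, $|\rho_j|$, $|p_j|$ and $r_j$. Since $B_k\le B_i+B_j$, at least two indices have $B_k\ge B/2$. At least two indices have $|\rho_k|\ge\bar\rho/3$. Some index has both properties, so \eqref{pq2} gives
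\begin{equation}\label{pigeon}
\max_k|p_k|B_k\gtrsim\bar\rho B,\qquad \max_j\fm_j^2\les\bar\rho\,\bar p .
\end{equation}

\emph{(i) Large frequencies.} Let $R\ge R_0$, with $R_0$ large, and $|\Phi|\le a/2$. We may assume $r_1\le r_2$. We have $|\pa^\nu(\om-r^2)|\les r^{-|\nu|}$. Hence $r_3^2=r_1^2+r_2^2+O(1)$, so $r_2,r_3\ge R/2$, and
\[
|v_3-v_2|\ge|\eta_3-\eta_2|\ge r_1-|\zeta|,\qquad a/2\le\om_3-\om_2\les Rr_1 .
\]
If $|\zeta|\le r_1/2$, the first inequality gives $B_1\ge r_1/2$. Otherwise $B_1\ge|p_2|/2\ge|\zeta|\ge r_1/2$. So $B\ge B_1\gtrsim r_1\gtrsim1/R$. It follows that
\[
\fm_1^2\les r_1|p_1|\les|p_1|B_1,\qquad \fm_2^2+\fm_3^2\les\bar\rho/R\les\bar\rho B,
\]
and \eqref{pigeon} finishes this case.

\emph{(ii) Bounded frequencies.} By \eqref{pigeon}, it suffices to show that $B\gtrsim\bar p$ when $R\le R_0$ and $|\Phi|$ is small. If this fails, there is a sequence of triads with $R\le R_0$, $\Phi\to0$, $\bar p>0$ and $B=o(\bar p)$. Along it,
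\begin{equation}\label{seq}
p_i/p_j\to1,\qquad q_i-q_j=o(\bar p),\qquad \zeta=o(r_*).
\end{equation}
After reflecting and passing to a subsequence, all $\rho_j>0$ and $\eta_j\to\eta_j^*$, where $\eta_3^*=\eta_1^*+\eta_2^*$.

By Lemma \ref{algebra}, one of the limits is zero. If only $\eta_1^*$ or only $\eta_2^*$ is zero, then $\Phi\ge a+o(1)$, which is false. If only $\eta_3^*$ is zero, then $v_1-v_2\to2\nabla\om(\eta_1^*)\ne0$ while $\bar p\sim p_1$ stays bounded. This contradicts \eqref{seq}. Hence all $r_j\to0$.

Now $\om_j^2=a(a+\sin^2\theta_j)+o(1)$, and $\om_3\ge\om_j+a+o(1)$ for $j=1,2$. So there is $c>0$ with
\begin{equation}\label{angles}
\sin^2\theta_3\ge\sin^2\theta_j+c,\qquad j=1,2 .
\end{equation}
For $j=1,2$ this gives $|z_j|\sim r_j$, hence $p_j\sim\rho_j/r_j^2$ and $\rho_j=o(\bar p)$. Therefore $r_3\sim\rho_3=o(p_3)$. In view of \eqref{pq}, we must have $z_3\ne0$, say $z_3>0$. Moreover, the second terms dominate in both formulas \eqref{pq} at $\eta_3$, so
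\[
q_3/p_3=-(1+o(1))\tan\theta_3 .
\]
Choose $j\in\{1,2\}$ with $z_j>0$. The first identity in \eqref{pq2} gives $q_j/p_j>-\tan\theta_j$. Since $\tan\theta_3\gtrsim1$, \eqref{seq} implies $\tan\theta_j\ge(1+o(1))\tan\theta_3$. But \eqref{angles} gives $\tan^2\theta_j\le(1-c)\tan^2\theta_3$, a contradiction.
\end{proof}

We use this to estimate the resonant part of $\cT$.

\begin{lemma}\label{core}
Let $0<\la\le\Lambda$. Suppose that $f_1,f_2,f_3$ have space-time Fourier transforms supported in $\{|\tau|\le c_0/3,\ |\xi|\ge\la\}$. Suppose also that one of them has frequencies $|\xi|\le\Lambda$, and that two of them have frequencies in rings of width $O(\la)$. Then
\[
|\cT_\R(f_1,f_2,f_3)|\les\la^{1/2}\log^2(2+T+\Lambda)\,\|f_1\|_{WY^0}\|f_2\|_{WL^2}\|f_3\|_{WL^2}.
\]
\end{lemma}
\begin{proof}
Normalize the three norms to $1$.

\emph{(i) Reduction to the plane.} The form is a finite sum of integrals of products of the waves $e^{it\om}f_j$ or their conjugates, with symbols $O(\bar\fm)$, where $\bar\fm=\max_j\fm(\xi_j)$. Terms with no conjugate or with three conjugates vanish, because $\om\ge a>c_0$. After conjugation and relabeling, each remaining term is an integral over
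\[
\xi_3=\xi_1+\xi_2,\qquad \tau_3=\tau_1+\tau_2+\Phi .
\]
In particular $|\Phi|\le c_0$.

Take absolute values, and average over simultaneous rotations of the $\xi_j$ about $e_3$. This replaces one Fourier transform by its $L^\infty$ norm on circles, and the other two by their $L^2$ norms on circles. We use $L^\infty$ for the function measured in $Y^0$, which is allowed since $H^{3/5}(\mathbb S^1)\subset L^\infty$.

Consider the triangle with sides $\rho_j=|\xi_{j\perp}|$. Let $|\zeta|$ be the sum of its two shorter sides minus the longest side. Then $|\zeta|\le\min\rho_j$, and by Heron's formula the area of the triangle is comparable to $(\rho_1\rho_2\rho_3|\zeta|)^{1/2}$. On functions of the $\rho_j$,
\[
d\xi_{1\perp}d\xi_{2\perp}=2\pi\frac{\rho_1\rho_2\rho_3}{\rm area}\,d\rho_1d\rho_2d\rho_3\sim\Big(\frac{\rho_1\rho_2\rho_3}{|\zeta|}\Big)^{1/2}d\rho_1d\rho_2d\rho_3 .
\]
If $\rho_1$ is the longest side, change the sign of $\rho_2$. If $\rho_2$ is the longest, change the sign of $\rho_1$. With $z_j$ the third component of $\xi_j$, the points $\eta_j=(\rho_j,z_j)$ then form a triad.

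Put $\varpi(\tau)=\mathbf 1_{|\tau|\le c_0/3}(T^{-1}+|\tau|)^{-1}$, so that $\|\varpi\|_{L^1}\les\ell$. We are left with
\[
J=\int\bar\fm\,|\zeta|^{-1/2}\prod_{j=1}^3\varpi(\tau_j)^{1/2}G_j(\tau_j,\eta_j),\qquad G_j\ge0,\quad\|G_j\|_{L^2(\R^3)}\les1 .
\]
For any $i\ne j$, the measure can be written as $d\tau_id\eta_id\tau_jd\eta_jd\zeta$. On the domain of integration, $|\zeta|\le r_*$ and $\la\le r_*\le\Lambda$.

\emph{(ii) Cauchy--Schwarz.} By Lemma \ref{transversal}, we may fix $k$ and restrict to the set where $\bar\fm^2\les|p_k|B_k$. Label the other indices $i,j$ so that $\eta_i$ lies in $O(1)$ squares of side $\la$. Note that
\[
B_k\les|v_i-v_j|+|\zeta||p_j|/\la .
\]
Let $\zeta_0=T^{-3}\jb\la^{-1}$. The part of $J$ with $|\zeta|\ge\zeta_0$ is $\les(J_1J_2)^{1/2}$, where
\[
J_1=\int G_i^2G_j^2\,\varpi(\tau_k)|p_k|,\qquad
J_2=\int_{|\zeta|\ge\zeta_0}G_k^2\,\varpi(\tau_i)\varpi(\tau_j)\Big(\frac{|v_i-v_j|}{|\zeta|}+\frac{|p_j|}\la\Big).
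\]

In $J_1$, fix the variables with indices $i$ and $j$. Then $|\pa_\zeta\tau_k|=|p_k|$, so $J_1\les\ell$ by \eqref{indicatrix}.

In $J_2$, fix $(\tau_k,\eta_k)$. The $\tau_i$ integral produces $(\varpi*\varpi)(\Phi\pm\tau_k)$. As a function of $(\eta_i,\zeta)$, the phase satisfies $|\nabla_{\eta_i}\Phi|=|v_i-v_j|$ and $|\pa_\zeta\Phi|=|p_j|$. For the first term, apply \eqref{indicatrix} in $\rho_i$ to the part $|\pa_{\rho_i}\Phi|$, and in $z_i$ to the part $|\pa_{z_i}\Phi|$. The other coordinate of $\eta_i$ contributes $\la$, and the $\zeta$ integral contributes a logarithm. For the second term, apply \eqref{indicatrix} in $\zeta$; the $\eta_i$ integral contributes $\la^2$. Thus $J_2\les\la\ell^2\log(2+T+\Lambda)$.

For $|\zeta|<\zeta_0$ we use only $\varpi\le T$, and put the weight $|\zeta|^{-1/2}$ in both factors of the Cauchy--Schwarz inequality. This part is $\les\zeta_0^{1/2}\la T^{3/2}\le\la^{1/2}$.
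\end{proof}

\begin{prop}[Trilinear estimates]\label{trilinear}
For $|I|\le2T$ and $|s|\le3/2$,
\begin{equation}\label{tri}
|\cT_I(f_1,f_2,f_3)|\les\ell^C\|f_1\|_{VY^{5/2}}\|f_2\|_{VH^s}\|f_3\|_{VH^{-s}} .
\end{equation}
For $s=0$ there are two improvements.
\begin{enumerate}
\item[(a)] If $\hat f_3$ is supported in $|\xi|\le\la_0\le1$, the bound gains a factor $\la_0^{1/2}$.
\item[(b)] Let $1\le K\le T$. If each of $\hat f_1,\hat f_2$ is supported in $|\xi|\le2K$ and in a ring of width $K^{-3}$, the bound gains a factor $K^{-1/2}$.
\end{enumerate}
\end{prop}
\begin{proof}
Split $f_j=f_j^\flat+f_j^\sharp$. For the terms with at least two factors $f_j^\sharp$, use \eqref{mod} and the product estimate
\begin{equation}\label{product}
|b(w_1,w_2,w_3)|\les\|w_1\|_{H^{5/2}}\|w_2\|_{H^s}\|w_3\|_{H^{-s}} .
\end{equation}
For these terms, Bernstein's inequality gives the gains in (a) and (b).

Decompose the other terms according to the dyadic $\la$ with $\min_j|\xi_j|\in[\la,2\la)$. For each $\la$ this is a sum of three products of sharp radial cutoffs. In each product one function has frequencies $\la\le|\xi|<2\la$. Cut the other two into a grid of rings of width $\la$. A ring of one of them interacts with $O(1)$ rings of the other. These cutoffs commute with $\Omega$, and they are orthogonal in the norms $W$ and $L^2_t$.

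If all three factors are flat, Lemma \ref{core} applies with $\Lambda=2\la$. If exactly one is sharp, put it in $L^2_{t,x}$, and put the other two in $L^4_{t,x}$ by Lemma \ref{strichartz} and \eqref{mod}. In both cases we get the factor $\la^{1/2}\log^2(2+T+\la)$. On interacting pieces,
\[
\jb{\xi_1}^{5/2}\jb{\xi_2}^s\jb{\xi_3}^{-s}\gtrsim\jb\la .
\]
Sum over the rings by Cauchy--Schwarz, and then use \eqref{mod}. The remaining sum $\sum_\la\la^{1/2}\jb\la^{-1}\log^2(2+T+\la)$ is $O(\ell^2)$, which proves \eqref{tri}. In case (a), only $\la\le\la_0$ occurs.

In case (b), the interactions with $\min|\xi_j|<K^{-3}$ gain $K^{-3/2}$ by the same argument. For the others we do not decompose further. If all factors are flat, Lemma \ref{core} with $\la=K^{-3}$ and $\Lambda=2K$ gains $K^{-3/2}$. If one is sharp, note that we may restrict $\hat f_3$ to $|\xi|\le4K$, which lies in a ring of width $8K$. The two $L^4$ estimates then contribute at most $CK^{-3/4}K^{1/4}$.
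\end{proof}

\section{Localization and decay of the spin waves}\label{sec5}
In this section we assume the hypotheses of Proposition \ref{boot}. By \eqref{interp}, \eqref{L2Linf} and \eqref{B2},
\begin{equation}\label{weak}
\|f\|_{V_TY^{23/2}}\les\ep_1,\qquad\|\psi\|_{L^2(I_T;L^\infty)}\les\ep_1\ell^3 .
\end{equation}

\begin{lemma}[Localization]\label{localization}
For $0\le t\le T_*$, $\la\le1$ and $R\ge2+t$,
\begin{align}
\|P_{\le\la}f(t)\|_{L^2}&\les\ep_1\la^{1/2}\log^C(2+t),\label{low}\\
\|\psi(t)\|_{L^2(|x|\ge R)}&\les\ep_1(\jb t/R)^{1/2}\log^CR .\label{tail}
\end{align}
\end{lemma}
\begin{proof}
At $t=0$, \eqref{low} follows from Bernstein's inequality, since $\|\psi_0\|_{L^{3/2}}\les\ep$. Now test \eqref{profile} with a fixed $\phi=P_{\le\la}\phi$ of unit norm. On each $I_T$, Proposition \ref{trilinear}(a) bounds the quadratic term by $\ep_1^2\la^{1/2}\ell^C$. The form of $\cN$ gives
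\[
|\jb{\cN,w}|\les\ep_1^2\|\psi\|_{L^\infty}\max_\cR\|\cR w\|_{L^\infty},
\]
where we move $\cR$ onto $w$ in the terms with constant $F$. By \eqref{weak} and \eqref{L2Linf}, this contributes $\ep_1^3\la^{1/2}\ell^6$. There are $O(\log(2+t))$ intervals, and \eqref{low} follows.

For \eqref{tail}, let $\chi_R=1-\chi(2|x|/R)$. For small $u$, the density \eqref{energy} satisfies $e(u)\gtrsim|\psi|^2$, because $a>0$. By \eqref{Lu}, $\pa_tu\cdot Lu=0$ pointwise. Since $\cP^2=\cP$, we obtain
\begin{equation}\label{flux}
\frac12\frac d{dt}\int\chi_R\,e(u)=-\sum_j\int\pa_j\chi_R\,\pa_ju\cdot\pa_tu+\jb{[\cP,\chi_R]\cP u,\pa_tu}.
\end{equation}
The first term is $O(\ep_1^2/R)$. For the second, set $\|w\|_*=\|(R^{-1}+|\xi|)^{-1/2}\hat w\|_{L^2}$. The symbol of $\cP$ satisfies
\[
|\cP(\xi)-\cP(\xi')|\les\frac{R^{-1}+|\xi-\xi'|}{(R^{-1}+|\xi|)^{1/2}(R^{-1}+|\xi'|)^{1/2}} .
\]
By Young's inequality the commutator term is therefore $O(R^{-1}\|u\|_*\|\pa_tu\|_*)$.

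Summing \eqref{low} over dyadic shells gives $\|\psi\|_*\les\ep_1\log^CR$. Also $\|w\|_*\les\|w\|_{L^{3/2}}$, which controls the nonlinear expressions $u-(\psi,0)$ and $u\times Lu$. So $\|u\|_*+\|\pa_tu\|_*\les\ep_1\log^CR$.

It remains to bound the initial value of $\int\chi_Re(u)$. By \eqref{data2} and integration by parts, $\|\jb x^{1/2}(u_0,\nabla u_0)\|_{L^2}\les\ep$. The same bound holds for $\cP u_0$, as $\jb x$ is an $A_2$ weight. So the initial value is $O(\ep^2/R)$, and integrating \eqref{flux} proves \eqref{tail}.
\end{proof}

We now choose the parameters. A small $\alpha\in(0,10^{-3})$, depending only on $a$, is fixed in Lemma \ref{early}. With $C_0$ from Lemma \ref{fibres}, set
\[
\beta=\frac\alpha{20},\qquad\gamma=\frac\beta{4C_0},\qquad\delta=\frac\gamma4,\qquad
K=T^\gamma,\qquad S_1=T^\alpha,\qquad S_2=T^{1-\beta}.
\]
For bounded $T$, all the estimates on $f$ and $\psi$ that we are going to prove follow from \eqref{B1}, \eqref{product} and Sobolev embedding. So we take $T$ large.

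For $1\le S\le T$, define the time-independent function
\[
\varphi_S=\big(\chi(|D|/K)-\chi(K|D|)\big)\,e^{-iS\om}\,\cB\Big(\chi\big(\tfrac{|x|}{KS}\big)\psi(S)\Big).
\]
Its frequencies lie in $K^{-1}\le|\xi|\le2K$, and
\begin{equation}\label{phiS}
\|\varphi_S\|_{H^{20}}+\|\tOm\varphi_S\|_{H^{10}}\les\ep_1,\qquad|\pa^\nu\hat\varphi_S|\les_\nu\ep_1(KS)^{3/2+|\nu|}.
\end{equation}
Lemma \ref{localization} and \eqref{B1} give $\|f(S)-\varphi_S\|_{L^2}\les\ep_1K^{-1/2}\ell^C\les\ep_1T^{-\delta}$. Summing \eqref{B3} over the dyadic intervals between $S$ and $2T$, we conclude that
\begin{equation}\label{approx}
\|f-\varphi_S\|_{V_TL^2}\les\ep_1S^{-\delta}.
\end{equation}

\begin{lemma}[The profile at time $S_1$]\label{early}
If $\alpha$ is small enough, there is a function $\varphi'$ which satisfies the first bound in \eqref{phiS} and
\[
\|\varphi_{S_1}-\varphi'\|_{L^2}\les\ep_1T^{-\alpha},\qquad\|Me^{it\om}\varphi'\|_{L^\infty}\les\ep_1T^{-11/10},
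\]
for $t\in[T,2T]$ and multipliers $M$ of order at most $12$.
\end{lemma}
\begin{proof}
Let $\cD=\det\nabla^2\om$ on $\R^3\setminus\{0\}$. It is axisymmetric. It does not vanish identically, by Lemma \ref{fibres} and the constant rank theorem. Since $|\xi|^2\om^2$ is a polynomial, $\om^9|\xi|^{24}\cD$ is a nonzero polynomial. The sublevel set estimate for polynomials gives $c,C>0$, depending only on $a$, such that
\[
\big|\{|\xi|\le2K:|\cD(\xi)|\le2T^{-1/100}\}\big|\les K^{2C}T^{-2c}.
\]
Define $\hat\varphi'=(1-\chi(T^{1/100}|\cD|))\hat\varphi_{S_1}$. We have $K\le T^\alpha$, and $|\hat\varphi_{S_1}|\les\ep_1T^{3\alpha}$ by \eqref{phiS}. The $L^2$ bound follows if $(C+4)\alpha\le c$.

Fix $(t,x)$, let $\mu=T^{-2/5}$, and split the Fourier integral of $e^{it\om}\varphi'$ with the cutoff $\chi(|x/t+\nabla\om|/\mu)$. The outer part is $O(\ep_1T^{-100})$ by Lemma \ref{nonstat}. By the area formula and Lemma \ref{fibres}, the inner part is an integral over a set of measure $O(T^{1/100}\mu^3)$. Including the multiplier, it is $\les\ep_1K^{12}T^{3\alpha+1/100-6/5}\le\ep_1T^{-11/10}$.
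\end{proof}

\begin{prop}[Decay of the quadratic terms]\label{gain}
Let $f_*$ be $f$ or $\varphi_{S_2}$. Let $Z$ be $i\om(D)$ or $\pa^\nu$ with $|\nu|\le9$. Then, for every interval $I\subset I_T$ and $|s|\le3/2$,
\[
|\cT_I(Zf_*,f_2,f_3)|\les\ep_1T^{-\beta\delta}\|f_2\|_{VH^s}\|f_3\|_{VH^{-s}} .
\]
Moreover, $\|\psi(t)\|_{L^\infty}\les\ep_1T^{-\beta\delta}$ on $I_T$.
\end{prop}
\begin{proof}
By \eqref{approx} and Lemma \ref{early}, $\|f_*-\varphi'\|_{V_TL^2}\les\ep_1T^{-\alpha\delta}$. Then \eqref{interp} and \eqref{B2} give
\[
\|f_*-\varphi'\|_{V_TY^{23/2}}\les\ep_1T^{-2\beta\delta}.
\]
So the contribution of $f_*-\varphi'$ is acceptable by \eqref{tri}. For $\varphi'$ we use Lemma \ref{early} and
\[
|b(w_1,w_2,w_3)|\les\|(w_1,\cK w_1)\|_{W^{2,\infty}}\|w_2\|_{H^s}\|w_3\|_{H^{-s}} .
\]
Integration in time gives the factor $\ep_1T^{-1/10}$. The same splitting and Sobolev embedding prove the $L^\infty$ bound.
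\end{proof}

\begin{lemma}[The profile at time $S_2$]\label{late}
Let $\varphi=\varphi_{S_2}$. Then
\[
\|\cU\varphi\|_{L^2(I_T;W^{12,\infty})}\les\ep_1T^{-\delta},\qquad
|\cT_{I_T}(\varphi,\varphi,f_3)|\les\ep_1^2T^{-\delta}\|f_3\|_{V_TL^2}.
\]
\end{lemma}
\begin{proof}
Let $\mu=K^{-C_0}/2$. Choose an even $\chi_0\in C_c^\infty(-1,1)$ with $\sum_{j\in\Z}\chi_0(\cdot-j)=1$. For $n\in\Z_{\ge0}\times\Z$ and $v\in\R^3$, put
\[
\Theta_n(v)=\chi_0(|v_\perp|/\mu-n_1)\,\chi_0(v_3/\mu-n_2),\qquad\varphi^n=\Theta_n(\nabla\om(D))\varphi .
\]
Then $\varphi=\sum\varphi^n$, with at most $T$ nonzero terms. The cutoffs are smooth, axisymmetric and boundedly overlapping. By Lemma \ref{fibres}, each $\hat\varphi^n$ is supported in $O(1)$ rings of width $K^{-3}$.

Our parameters satisfy $KS_2+K^2/\mu\les\mu T^{1-\beta/2}$. So Lemma \ref{nonstat} applies. For $t\in I_T$ and $M$ of order at most $12$, it gives
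\begin{equation}\label{separate}
|Me^{it\om}\varphi^n(x)|\les\ep_1T^{-100}\qquad\text{if }\operatorname{dist}(-x/t,\operatorname{supp}\Theta_n)\ge\mu .
\end{equation}
For each $(t,x)$ this covers all but $O(1)$ indices. By Lemma \ref{strichartz},
\[
\|Me^{it\om}\varphi\|_{L^2(I_T;L^\infty)}^2\les\sum_n\|Me^{it\om}\varphi^n\|_{L^2(I_T;L^\infty)}^2+\ep_1^2T^{-1}\les\ep_1^2K^{-3}\ell .
\]

For the second estimate, expand both copies of $\varphi$. By \eqref{separate}, the pairs with $|n-n'|>10$ contribute $O(\ep_1^2T^{-90}\|f_3\|_{V_TL^2})$. By Proposition \ref{trilinear}(b), the remaining pairs contribute at most
\[
CK^{-1/2}\ell^C\sum_{|n-n'|\le10}\|\varphi^n\|_{Y^{5/2}}\|\varphi^{n'}\|_{L^2}\|f_3\|_{V_TL^2}\les\ep_1^2T^{-2\delta}\ell^C\|f_3\|_{V_TL^2}.\qedhere
\]
\end{proof}

Interpolating \eqref{approx} with the bounds in $V_TH^{19}$ gives, for $k\le12$,
\[
\|f-\varphi_{S_2}\|_{V_TH^{k+2}}\les\ep_1S_2^{-\delta(17-k)/19}.
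\]
Together with \eqref{L2Linf} and Lemma \ref{late}, this yields
\begin{equation}\label{strong}
\|\psi\|_{L^2(I_T;W^{1,\infty})}\les\ep_1T^{-\delta/2},\qquad\|\psi\|_{L^2(I_T;W^{12,\infty})}\les\ep_1T^{-\delta/5}.
\end{equation}
We also need a norm on which multipliers of order $0$ are bounded. Let $p_0=100/\delta$ and $N(t)=\|\psi(t)\|_{W^{12,p_0}}$. Then $N\les\ep_1$, and interpolation between \eqref{strong} and \eqref{B1} gives
\begin{equation}\label{N}
\int_0^{T_*}N^2\,dt\les\ep_1^2\sum_TT^{\frac2{p_0}-\frac{2\delta}5(1-\frac2{p_0})}\les\ep_1^2 .
\end{equation}

\section{Proof of Proposition \ref{boot} and Theorem \ref{main}}\label{sec6}
We improve \eqref{B3}, \eqref{B1} and \eqref{B2} in turn, under the hypotheses of Proposition \ref{boot}.

\begin{prop}\label{P1}
We have $\|f\|_{\dot V_TL^2}\les\ep_1^2T^{-\delta}$.
\end{prop}
\begin{proof}
Take $t_0<\dots<t_n$ in $I_T$. Put
\[
d_j=f(t_{j+1})-f(t_j),\qquad\Sigma^2=\sum_j\|d_j\|_{L^2}^2,\qquad\phi=-i\sum_j\mathbf 1_{[t_j,t_{j+1})}d_j .
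\]
Then $\|\phi\|_{V_TL^2}\les\Sigma$. With $\varphi=\varphi_{S_2}$, equation \eqref{profile} gives
\[
\Sigma^2=\cT_{I_T}(\varphi,\varphi,\phi)+\cT_{I_T}(f+\varphi,f-\varphi,\phi)+\int_{I_T}\jb{\cN,\cU\phi}\,dt .
\]
The first term is $O(\ep_1^2T^{-\delta}\Sigma)$ by Lemma \ref{late}. The second is $O(\ep_1^2T^{-\beta\delta}T^{-(1-\beta)\delta}\Sigma)$ by Proposition \ref{gain} and \eqref{approx}. Since $\|\cN\|_{L^2}\les\ep_1\|\psi\|_{W^{1,\infty}}^2$, the third is $O(\ep_1^3T^{-\delta}\Sigma)$ by \eqref{strong}.
\end{proof}

For the higher norms, consider the family
\[
\cW=\{\pa^\nu\psi:|\nu|\le19\}\cup\{\pa^\nu\tOm\psi:|\nu|\le9\}.
\]
For $w\in\cW$ write $w=\cU f_w$, so that $f_w$ is $\pa^\nu f$ or $\pa^\nu\tOm f$. By \eqref{B1} and \eqref{B2},
\[
\|w\|_{H^1}+\|f_w\|_{V_TH^{1/2}}\les\ep_1 .
\]
Differentiating \eqref{eq}, or its linearization, we obtain
\begin{equation}\label{weq}
-i\pa_tw=\cL w+\bA\cdot\nabla w+2Q(\psi,w)+F_2+F_3 .
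\end{equation}
By the Leibniz rule, $F_2$ is a real linear combination of terms $Q(\pa^\nu\psi,w')$, where $|\nu|\le9$ and $w',\pa_1w',\pa_2w',\pa_3w'\in\cW$. In particular $\|f_{w'}\|_{V_TH^{3/2}}\les\ep_1$. The term $F_3$ is the rest of the derivative of $\cN$. We have
\begin{equation}\label{errors}
\begin{gathered}
\|Q(\psi,w)\|_{H^1}+\|F_2\|_{H^1}\les\ep_1N,\qquad\|F_3\|_{H^1}\les\ep_1N^2,\\
\|(\bA,g-1)\|_{W^{1,\infty}}+\|\pa_tg\|_{L^\infty}+\|\pa_t\psi-i\cL\psi\|_{W^{1,p_0}}\les N^2 .
\end{gathered}
\end{equation}
To see the bound for $F_3$, note that each term of $F_3$ and $\nabla F_3$ is at least cubic. One factor has at most $20$ derivatives on $\psi$, or at most $10$ on $\tOm\psi$, and we put it in $L^2$. All other factors have at most $11$ derivatives on $\psi$. We bound them in $L^\infty$, using that $W^{12,p_0}\subset W^{11,\infty}$ is an algebra on which $\cR$ and $\cK$ are bounded. The other bounds follow in the same way.

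\begin{prop}\label{P2}
For $w\in\cW$ we have $\sup_t\|w(t)\|_{H^1}^2+\sup_T\|f_w\|_{V_TH^{1/2}}^2\les\ep^2+\ep_1^3$.
\end{prop}
\begin{proof}
\emph{(i) The energy estimate.} Write $\cL=-\Delta+\cL_0$, so that $\cL_0\ge a$ is bounded. We add to the energy a cubic correction of normal form type \cite{S}:
\[
E(w)=\int g|\nabla w|^2+\jb{\cL_0w,w}+2b(\psi,w,w)\sim\|w\|_{H^1}^2 .
\]
Apply \eqref{weighted} to $\nabla w$, and use \eqref{weq} and \eqref{errors}. The terms which are quadratic in $w$ cancel, and we get
\[
\frac d{dt}\Big(\int g|\nabla w|^2+\jb{\cL_0w,w}\Big)=-4b(\psi,w,i\cL w)-2\jb{F_2,i\cL w}+O(\ep_1^2N^2).
\]
Since $\|\pa_tw-i\cL w\|_{L^2}\les\ep_1N$, we also have
\[
\frac d{dt}\,2b(\psi,w,w)=2b(i\cL\psi,w,w)+4b(\psi,w,i\cL w)+O(\ep_1^2N^2).
\]
Therefore
\[
\frac d{dt}E(w)=2b(i\cL\psi,w,w)-2\jb{F_2,i\cL w}+O(\ep_1^2N^2).
\]
The integrals of the two cubic terms over an interval $I\subset I_T$ are linear combinations of
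\[
\cT_I(i\om f,f_w,f_w)\qquad\text{and}\qquad\cT_I(\pa^\nu f,f_{w'},i\om f_w).
\]
Proposition \ref{gain}, with $s=0$ and $s=3/2$ respectively, bounds these by $C\ep_1^3T^{-\beta\delta}$. Summing over dyadic $T$ and using \eqref{N}, we obtain $E(w)\les\ep^2+\ep_1^3$.

\emph{(ii) The variation.} For $t_0<\dots<t_n$ in $I_T$, put
\[
d_j=f_w(t_{j+1})-f_w(t_j),\qquad\phi=-i\sum_j\mathbf 1_{[t_j,t_{j+1})}\jb Dd_j .
\]
Then $\|\phi\|_{V_TH^{-1/2}}\les\ep_1$ by \eqref{B2}, and $\|\phi\|_{L^\infty_tL^2}\les\ep_1$ by \eqref{B1}. From \eqref{weq},
\[
\sum_j\|d_j\|_{H^{1/2}}^2=\int_{I_T}\jb{2Q(\psi,w)+F_2,\cU\phi}\,dt+\int_{I_T}\jb{\bA\cdot\nabla w+F_3,\cU\phi}\,dt .
\]
The first integral is $O(\ep_1^3)$ by Proposition \ref{gain} with $s=1/2$. The second is $O(\ep_1^4)$ by \eqref{errors} and \eqref{N}. Together with (i), this proves the bound in $V_TH^{1/2}$.
\end{proof}

Propositions \ref{P1} and \ref{P2} prove Proposition \ref{boot}.

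\begin{proof}[Proof of Theorem \ref{main}]
First assume that $\psi_0,\tOm\psi_0\in H^\infty$. The suprema of the left-hand sides of \eqref{B1}--\eqref{B3} depend continuously on $T_*$, and they are $O(\ep)$ for small $T_*$. Take $\ep_1=\ep^{2/3}$. By Propositions \ref{boot} and \ref{local} and a continuity argument, the solution exists for all $t\ge0$, and \eqref{B1}--\eqref{B3} hold with $\ep_1=C\ep$. Using also Proposition \ref{gain}, we get for $t'\ge t\ge0$
\begin{equation}\label{final}
\|\psi(t)\|_{H^{20}}\les\ep,\qquad\|\psi(t)\|_{L^\infty}\les\ep\jb t^{-\beta\delta},\qquad\|f(t')-f(t)\|_{L^2}\les\ep\jb t^{-\delta}.
\end{equation}

For general data, convolve $\psi_0$ with radial mollifiers. This preserves \eqref{data2}. By Proposition \ref{local} and interpolation, the corresponding solutions converge in $C([0,t];H^{19})$ for every $t$. The limit solves \eqref{eq} and satisfies \eqref{final}. Uniqueness follows from the difference estimate, since a second solution stays in the stereographic chart near any time at which it agrees with this one.

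The bounds \eqref{thm-bounds} now follow, because
\[
\|H_d\|_{L^\infty}\les\|u\|_{W^{1,4}}\les\|u\|_{L^\infty}^{1/2}\|u\|_{H^2}^{1/2}.
\]
By \eqref{final}, $f(t)$ converges to some $f_+\in H^{20}$, with $\|f(t)-f_+\|_{H^{19}}\les\ep\jb t^{-\delta/20}$. Set $\psi_+=\cB^{-1}f_+$, so that $e^{it\cL}\psi_+=\cU f_+$. The Moser inequalities give
\[
\|m_1+im_2-\psi\|_{H^{19}}+\|m_3-1\|_{H^{19}}\les\ep\|\psi\|_{L^\infty}.
\]
This proves \eqref{thm-scatter} for $t\ge0$, with $\delta_0=\beta\delta/2$. Finally, \eqref{LL} is invariant under $m(t,x)\mapsto Jm(-t,Jx)$, where $J=\operatorname{diag}(1,-1,1)$. This gives the result for $t\le0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B} I. Bejenaru, \emph{Global results for Schr\"odinger maps in dimensions $n\ge3$}, Comm. Partial Differential Equations 33 (2008).
\bibitem{BBC} I. Bejenaru, V. Borges and T. Chan, \emph{Transference theory for the trilinear restriction estimate and an application to the quadratic NLS in 3D}, arXiv:2610.22237.
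\bibitem{BIKT} I. Bejenaru, A. Ionescu, C. Kenig and D. Tataru, \emph{Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces}, Ann. of Math. 173 (2011).
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{CF} G. Carbou and P. Fabrie, \emph{Regular solutions for Landau--Lifschitz equation in $\R^3$}, Commun. Appl. Anal. 5 (2001).
\bibitem{CW} B. Chen and Y. Wang, \emph{Existence and uniqueness of local regular solution to the Schr\"odinger flow from a bounded domain in $\R^3$ into $\mathbb S^2$}, arXiv:2111.14077.
\bibitem{DIP} Y. Deng, A. Ionescu and B. Pausader, \emph{The Euler--Maxwell system for electrons: global solutions in 2D}, Arch. Ration. Mech. Anal. 225 (2017).
\bibitem{GMS} P. Germain, N. Masmoudi and J. Shatah, \emph{Global solutions for 3D quadratic Schr\"odinger equations}, Int. Math. Res. Not. (2009).
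\bibitem{GPW} Y. Guo, B. Pausader and K. Widmayer, \emph{Global axisymmetric Euler flows with rotation}, Invent. Math. 231 (2023).
\bibitem{GLNW} Z. Guo, S. Lee, K. Nakanishi and C. Wang, \emph{Generalized Strichartz estimates and scattering for 3D Zakharov system}, Comm. Math. Phys. 331 (2014).
\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
\bibitem{HHJZ} X. Hao, J. Huang, N. Jiang and L. Zhao, \emph{Asymptotic behavior of 3-D evolutionary model of magnetoelasticity for small data}, arXiv:2402.11587.
\bibitem{HMN} N. Hayashi, C. Miao and P. Naumkin, \emph{Global existence of small solutions to the generalized derivative nonlinear Schr\"odinger equation}, Asymptot. Anal. 21 (1999).
\bibitem{HK} C. Herring and C. Kittel, \emph{On the theory of spin waves in ferromagnetic media}, Phys. Rev. 81 (1951).
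\bibitem{HP} T. Holstein and H. Primakoff, \emph{Field dependence of the intrinsic domain magnetization of a ferromagnet}, Phys. Rev. 58 (1940).
\bibitem{HZ} J. Huang and L. Zhao, \emph{Asymptotic behaviors of incompressible Schr\"odinger flow for small data in three dimensions}, arXiv preprint, 2021.
\bibitem{IMS} S. Ibrahim, C. Melcher and I. Shimizu, \emph{Asymptotic stability of Bloch wall for dispersive Landau--Lifshitz equation}, arXiv:2610.22978.
\bibitem{IK} A. Ionescu and C. Kenig, \emph{Low-regularity Schr\"odinger maps, II: global well-posedness in dimensions $d\ge3$}, Comm. Math. Phys. 271 (2007).
\bibitem{IP} A. Ionescu and B. Pausader, \emph{Global solutions of quasilinear systems of Klein--Gordon equations in 3D}, J. Eur. Math. Soc. 16 (2014).
\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, \emph{Global solutions to Maxwell equations in a ferromagnetic medium}, Ann. Henri Poincar\'e 1 (2000).
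\bibitem{LL} L. Landau and E. Lifshitz, \emph{On the theory of the dispersion of magnetic permeability in ferromagnetic bodies}, Phys. Z. Sowjetunion 8 (1935).
\bibitem{S} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{SSB} P.-L. Sulem, C. Sulem and C. Bardos, \emph{On the continuous limit for a system of classical spins}, Comm. Math. Phys. 107 (1986).
\bibitem{T} T. Tao, \emph{Multilinear weighted convolution of $L^2$ functions, and applications to nonlinear dispersive equations}, Amer. J. Math. 123 (2001).
\bibitem{V} A. Visintin, \emph{On Landau--Lifshitz' equations for ferromagnetism}, Japan J. Appl. Math. 2 (1985).
\end{thebibliography}

\end{document}
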